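\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title{Multiple recurrence in polynomial time and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Along independent polynomials, and along distinct fractional powers, a
set of measure $\alpha$ has multiple returns almost as large as those
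of a random set. We show that for distinct non-integer rational powers,
and for flows along polynomials of distinct degrees, such a return
occurs within a time polynomial in $1/\alpha$. This gives a power
saving in a Szemer\'edi type theorem of arbitrary length: a subset of
$\{1,\ldots,N\}$ with no configuration
$x,x+\fl{n^{c_1}},\ldots,x+\fl{n^{c_k}}$ has $O(N^{1-c})$ elements.
We also show that every Borel set of reals of Hausdorff dimension close
enough to $1$ contains a configuration $x,x+t,x+t^2,\ldots,x+t^k$.
Both statements are false for arithmetic progressions.
\end{abstract}

\maketitle

\section{Introduction and results in ergodic theory}

\subsection{Background}
Let $A$ be a set of measure $\alpha>0$ in a measure preserving system
$(X,\cX,\mu,T)$, and let $p_1,\ldots,p_k$ be integer polynomials
vanishing at $0$. Bergelson and Leibman~\cite{BL} proved that
$A\cap T^{-p_1(n)}A\cap\cdots\cap T^{-p_k(n)}A$ has positive measure
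for some $n\geq1$. For rationally independent polynomials,
Frantzikinakis and Kra~\cite{FK} found that the measure exceeds
$\alpha^{k+1}-\varepsilon$ for a syndetic set of $n$. This fails for
linear polynomials~\cite{BHK}. Frantzikinakis later obtained the same
lower bound for some $n$ with iterates $\fl{n^{c_1}},\ldots,\fl{n^{c_k}}$,
where the $c_i$ are distinct positive non-integers, first for one
transformation~\cite{Fr1} and then for commuting ones~\cite{Fr2}.

These theorems do not say how long one must wait for such an $n$. The
question is a strong form of the problem of finding bounds in the
corresponding Szemer\'edi type theorems. For polynomials of distinct
degrees, work of Peluse~\cite{Pe}, Peluse and Prendiville~\cite{PP},
and Shao and Wang~\cite{SW} led to density bounds of the form
$(\log N)^{-c}$, corresponding to a waiting time $\exp(\alpha^{-C})$.
See \cite{GMZ} for higher dimensions and \cite{KMPW} for the real line.

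The best one can hope for is a waiting time $\alpha^{-C}$, which
corresponds to a \emph{power saving} $N^{-c}$ in the density. Power
savings are known for patterns with two points: for fractional powers
see~\cite{OK}, and for squares see~\cite{OA}, which improves on the
bound of Green and Sawhney~\cite{GS}. For three term progressions
Behrend's example~\cite{Be} rules out a power saving, and large
intersections require tower type bounds~\cite{FPZ}. We know of no
earlier power saving in the integers for a pattern
$x,x+a_1(n),\ldots,x+a_k(n)$ with $k\geq2$ and iterates of polynomial
growth such as those above. We prove one for every $k$, together with
the optimal size of the intersection.

\subsection{Ergodic Results}
Throughout, $0<c_1<\cdots<c_k$ are \emph{non-integer rational numbers}
and $p_1,\ldots,p_k$ are real polynomials of degrees
$1\leq d_1<\cdots<d_k$. Positive constants $C,c$ may change from line
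to line and depend only on these data, unless we say otherwise. For
$0<\alpha\leq1$ and $0<\varepsilon<1$ we write
$$
R(\alpha,\varepsilon)=(2/\alpha)^{C\varepsilon^{-5}},\qquad
R'(\alpha,\varepsilon)=\exp\bigl(C\varepsilon^{-3}\log^2(2/\alpha)\bigr),
$$
with $C$ sufficiently large. Our main result is the following.

\begin{theorem}\label{T:main}
Let $(X,\cX,\mu,T)$ be a measure preserving system and let
$\mu(A)=\alpha>0$. For all $0<\varepsilon<1$ and $n_0\geq1$ there is an
integer $n\in[n_0,n_0R(\alpha,\varepsilon)]$ such that
$$
\mu\bigl(A\cap T^{-\fl{n^{c_1}}}A\cap\cdots\cap
T^{-\fl{n^{c_k}}}A\bigr)\geq(1-\varepsilon)\alpha^{k+1}.
$$
\end{theorem}

No ergodicity is assumed. Mixing of all orders shows that
$\alpha^{k+1}$ cannot be increased. The waiting time is optimal up to
the exponent: if $A$ is one point of the rotation on $\Z/q\Z$, then the
intersection is empty for $1\leq n<\alpha^{-1/c_1}$.

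For flows we get the same conclusion along polynomials.

\begin{theorem}\label{T:flow}
Let $(T^t)_{t\in\R}$ be a measurable measure preserving flow on
$(X,\cX,\mu)$ and let $\mu(A)=\alpha>0$. For all $0<\varepsilon<1$ and
$n_0\geq1$ there is a real $t\in[n_0,n_0R(\alpha,\varepsilon)]$ such that
$$
\mu\bigl(A\cap T^{-p_1(t)}A\cap\cdots\cap T^{-p_k(t)}A\bigr)
\geq(1-\varepsilon)\alpha^{k+1}.
$$
\end{theorem}

For commuting transformations our bound is quasipolynomial.

\begin{theorem}\label{T:commuting}
Let $T_1,\ldots,T_k$ be commuting measure preserving transformations of
$(X,\cX,\mu)$ and let $\mu(A)=\alpha>0$. For all $0<\varepsilon<1$ and
$n_0\geq1$ there is an integer $n\in[n_0,n_0R'(\alpha,\varepsilon)]$
such that
$$
\mu\bigl(A\cap T_1^{-\fl{n^{c_1}}}A\cap\cdots\cap
T_k^{-\fl{n^{c_k}}}A\bigr)\geq(1-\varepsilon)\alpha^{k+1}.
$$
\end{theorem}

We do not obtain a power saving for integer polynomials at integer
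times. There the rational Kronecker factor, which is characteristic
by~\cite{FK}, is a real obstacle: an example in Section~\ref{S:comb}
shows that Theorem~\ref{T:main} is false for the iterates $n$,
$2n+n^2$. We leave open the case of $n,n^2,\ldots,n^k$, as well as
irrational exponents.

The one deep input is the multilinear Weyl inequality of Kosz, Mirek,
Peluse, Wan and Wright~\cite{KMPWW}. Following Bourgain~\cite{Bo}, such
an inequality is usually combined with a pigeonhole argument over about
$\alpha^{-C}$ dyadic scales. We can afford only $O(\log(2/\alpha))$
scales. With so few, entropy gives no more than a Frostman condition
near a typical point, at each of the $k$ lengths that occur in the
pattern. The set may be very sparse between these lengths, so the Weyl
inequality cannot be applied to it directly. The main step,
Proposition~\ref{P:relative}, lets an adversary choose the binary
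digits between the lengths. Each strategy of the adversary produces a
configuration in $k$ dimensions, to which the Weyl inequality applies
with no loss in $\alpha$. Fractional powers are brought within reach of
the same inequality by the substitution $n=uh^M$
(Lemma~\ref{L:fractional}).

The use of entropy along a dyadic tree goes back to Furstenberg;
see~\cite{HS}. Frostman conditions were combined with smoothing
inequalities in \cite{FGP,Kr,KOS}.

\section{Combinatorial Results}\label{S:comb}

We derive the ergodic theorems from finite statements. We write
$|\cdot|$ for cardinality or Lebesgue measure.

\begin{theorem}\label{T:finite}
Let $\Lambda\subset\{1,\ldots,N\}$ have $\alpha N>0$ elements, and let
$0<\varepsilon<1$, $n_0\geq1$, $R=R(\alpha,\varepsilon)$. If
$N\geq(n_0R)^{c_k}$, then for some integer $n\in[n_0,n_0R]$ there are at
least $(1-\varepsilon)\alpha^{k+1}N$ values of $x$ with
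\begin{equation}\label{E:pattern}
x,\ x+\fl{n^{c_1}},\ \ldots,\ x+\fl{n^{c_k}}\in\Lambda .
\end{equation}
\end{theorem}

Take $\varepsilon=1/2$, and take $n_0$ so large that the points in
\eqref{E:pattern} are distinct for all $n\geq n_0$. We get:

\begin{corollary}
If $\Lambda\subset\{1,\ldots,N\}$ contains no $k+1$ distinct points of
the form \eqref{E:pattern}, then $|\Lambda|\leq CN^{1-c}$.
\end{corollary}

In particular these configurations occur in every set of positive
integers whose reciprocals have infinite sum. In higher dimensions we
prove:

\begin{theorem}\label{T:multi}
Let $\Lambda\subset\{1,\ldots,N\}^k$ have $\alpha N^k>0$ elements, and
let $0<\varepsilon<1$, $n_0\geq1$, $R'=R'(\alpha,\varepsilon)$. If
$N\geq(n_0R')^{c_k}$, then for some integer $n\in[n_0,n_0R']$ there are
at least $(1-\varepsilon)\alpha^{k+1}N^k$ values of $x$ with
$$
x,\ x+\fl{n^{c_1}}e_1,\ \ldots,\ x+\fl{n^{c_k}}e_k\in\Lambda ,
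$$
where $e_1,\ldots,e_k$ is the standard basis. Hence a set with no such
configuration has density at most $C\exp(-c\sqrt{\log N})$.
\end{theorem}

On the real line, Krause, Mirek, Peluse and Wright~\cite{KMPW} found
polynomial configurations in sets of density $(\log\log N)^{-c}$. The
next result lowers this to $N^{-c}$.

\begin{theorem}\label{T:real}
Let $\Lambda\subset[0,N]$ have measure $\alpha N>0$, and let
$0<\varepsilon<1$, $n_0\geq1$, $R=R(\alpha,\varepsilon)$. If
$N\geq(n_0R)^{d_k}$, then there is an integer $j$ with
$[2^{j-1},2^j]\subset[n_0,n_0R]$ such that the average of
$$
|\Lambda\cap(\Lambda-p_1(t))\cap\cdots\cap(\Lambda-p_k(t))|
$$
over $t\in[2^{j-1},2^j]$ is at least $(1-\varepsilon)\alpha^{k+1}N$.
\end{theorem}

The method also works at small scales. Bourgain~\cite{Bo} showed that a
subset of $[0,1]$ of measure $\alpha$ contains $x,x+t,x+t^2$ with $t$
bounded below in terms of $\alpha$; the bound in~\cite{DGR} is doubly
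exponentially small. Three term patterns in sets of large dimension
have been found under a Fourier decay hypothesis~\cite{FGP}, and related
results without Fourier decay appear in \cite{Kr,KOS,Zhu}. We show that
dimension alone forces any prescribed monomial pattern, of any length.
By contrast, a set of dimension $1$ need not contain a three term
arithmetic progression~\cite{Ke}.

\begin{theorem}\label{T:fractal}
Let $p_1,\ldots,p_k$ be nonzero real monomials of distinct positive
degrees, and let $\Lambda\subset\R$ be a Borel set.
\begin{enumerate}
\item If $\Lambda\subset[0,1]$ has measure $\alpha>0$, then
$x,x+p_1(t),\ldots,x+p_k(t)\in\Lambda$ for some $x$ and some
$t\geq(\alpha/2)^C$.
\item If $\Lambda$ has Hausdorff dimension greater than $1-c$, then it
contains $k+1$ distinct points $x,x+p_1(t),\ldots,x+p_k(t)$ with $t>0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{T:fractal}(2) is proved in Section~\ref{S:fractal}, and
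the other finite statements in Section~\ref{S:recurrence}.

\begin{proof}[Proof of Theorems~\ref{T:main}, \ref{T:flow} and
\ref{T:commuting}]
Put $R=R(\alpha/2,\varepsilon/2)$ and let $S$ be a large integer. Choose
points $x_0,x_1,\ldots$ of $X$ independently with law $\mu$, and set
$$
\Lambda=\{sS+t\colon s\geq0,\ 1\leq t\leq S,\ T^tx_s\in A\}.
$$
By the law of large numbers, almost surely $\Lambda$ has density
$\alpha$, and for each $n\leq n_0R$ the set of $x$ satisfying
\eqref{E:pattern} has upper density at most
$$
\mu\bigl(A\cap T^{-\fl{n^{c_1}}}A\cap\cdots\cap T^{-\fl{n^{c_k}}}A\bigr)
+(n_0R)^{c_k}/S .
$$
Apply Theorem~\ref{T:finite} to $\Lambda\cap[1,N]$ with $\varepsilon/2$
in place of $\varepsilon$. Some $n\in[n_0,n_0R]$ serves for infinitely
many $N$. Taking $S$ large, and increasing the constant in the
definition of $R(\alpha,\varepsilon)$, gives Theorem~\ref{T:main}.

Theorem~\ref{T:commuting} follows in the same way from
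Theorem~\ref{T:multi}, by placing independent orbits on cubes of side
$S$. For Theorem~\ref{T:flow}, use real $t\in(0,S]$ and apply the law of
large numbers to the finitely many averages in Theorem~\ref{T:real}.
\end{proof}

We end the section with the example promised above.

\begin{example}
Let $N=2^{2^s}$. For $0\leq t<s$, Behrend's construction~\cite{Be} gives
a set $S_t\subset[0,2^{2^t-1})$ of at least $2^{2^t}\exp(-C2^{t/2})$
integers with no nontrivial three term progression. The set
$$
\Lambda=\Bigl\{\sum_{t<s}z_t2^{2^t}\colon z_t\in S_t\Bigr\}\subset[0,N)
$$
has density at least $\exp(-C\sqrt{\log N})$. Suppose that it contains
$x$, $x+n$ and $x+2n+n^2$, where $n\geq1$. Since $n$ is even and $n<N$,
there is $t<s$ such that $n$ is divisible by $2^{2^t}$ but not by
$2^{2^{t+1}}$. The three points have the same digits $z_{t'}$ for
$t'<t$, and $2^{2^{t+1}}$ divides $n^2$. So their digits $z,z',z''$ in
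position $t$ satisfy $z\neq z'$ and $z+z''\equiv2z'\pmod{2^{2^t}}$. By
the size of the digits this congruence is an equality, a contradiction.
Thus there is no power saving for the independent polynomials $n$,
$2n+n^2$.
\end{example}

\section{Smoothing estimates}

\subsection{Preliminaries}
Let $\K$ be $\Z$ or $\R$, with counting or Lebesgue measure; integrals
over $\Z$ are sums. For a probability measure $\nu$ on $\K^k$ and
functions $F_1,\ldots,F_k$ on $\K^k$, put
$$
\cA_\nu(F_1,\ldots,F_k)(x)=\int\prod_{i=1}^kF_i(x+a_ie_i)\,d\nu(a).
$$

\begin{definition}\label{D:smoothing}
Let $K\geq1$, $0<\sigma\leq1$ and $\delta_0\geq0$. We say that $\nu$ is
\emph{smoothing at lengths $\ell_1,\ldots,\ell_k$ down to $\delta_0$},
with constants $K,\sigma$, if it is supported in
$\prod_i[-\ell_i,\ell_i]$ and the following holds. Let $\Pi$ be a
product of intervals of $\K$ of measures at least
$\ell_1,\ldots,\ell_k$, and let $F_1,\ldots,F_k\colon\K^k\to[-1,1]$ be
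Borel functions vanishing outside $\Pi$. Suppose that $\delta>0$,
$\delta\geq\delta_0$, and that for some $l$ the integral of $F_l$ over
every segment parallel to $e_l$ has absolute value at most
$\delta\ell_l$. Then
\begin{equation}\label{E:smoothing}
\|\cA_\nu(F_1,\ldots,F_k)\|_1\leq K\delta^\sigma|\Pi| .
\end{equation}
\end{definition}

This property passes to functions of one variable.

\begin{lemma}\label{L:line}
Let $\nu$ and $\delta$ be as in Definition~\ref{D:smoothing}. Let
$f_1,\ldots,f_k\colon\K\to[-1,1]$ vanish outside an interval of measure
$N\geq\max_i\ell_i$, and suppose that for some $l$ the integral of $f_l$
over every interval has absolute value at most $\delta\ell_l$. Then
$$
\int_\K\Bigl|\int\prod_{i=1}^kf_i(x+a_i)\,d\nu(a)\Bigr|\,dx
\leq C_kK\delta^\sigma N .
$$
\end{lemma}

\begin{proof}
Let $\Pi=\K^k\cap\prod_i[-2\ell_i,2\ell_i]$ and
$\Pi'=\K^k\cap\prod_i[-\ell_i,\ell_i]$, so that $|\Pi|\leq3^k|\Pi'|$.
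For $x\in\K$ apply \eqref{E:smoothing} to
$F_i(t)=f_i(x+t_1+\cdots+t_k){\bf 1}_\Pi(t)$. At $t\in\Pi'$, the value of
$\cA_\nu(F_1,\ldots,F_k)$ is the inner integral in the statement,
evaluated at $x+t_1+\cdots+t_k$. The $F_i$ vanish unless $x$ lies in a
set of measure $O_k(N)$. Integrate over $x$.
\end{proof}

We use the multilinear Weyl inequality and its real counterpart with
all exponents equal to $k+1$. The symbol $\E$ denotes an average.

\begin{theorem}[\cite{KMPWW}]\label{T:weyl}
Let $q_1,\ldots,q_k$ be polynomials with coefficients in $\K$ and
distinct positive degrees. There are $C,c>0$, depending only on these
polynomials, with the following property. Let $V,Y\geq1$,
$1\leq l\leq k$ and $\omega=VY^{-\deg q_l}$. If $\K=\R$, let
$\mathfrak M=[-\omega,\omega]$. If $\K=\Z$, let $\mathfrak M$ be the set
of points within $\omega$ of a rational with denominator at most $V$.
Suppose that $F_1,\ldots,F_k\in L^{k+1}(\K^k)$, that $F_l\in L^2(\K^k)$,
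and that the Fourier transform of $F_l$ in the $l$-th variable vanishes
on $\mathfrak M$. Then
$$
\Bigl\|\E_{y\in\K\cap(0,Y]}\prod_{i=1}^kF_i(x+q_i(y)e_i)\Bigr\|_{(k+1)/k}
\leq C(V^{-c}+Y^{-c})\prod_{i=1}^k\|F_i\|_{k+1}.
$$
\end{theorem}

The following remarks apply to both verifications of
\eqref{E:smoothing} below. The left side is at most $|\Pi|$, so we may
assume that $\delta$ is smaller than any given constant. On $\R^k$, the
left side equals $\int F_0\,\cA_\nu(F_1,\ldots,F_k)$ for some $F_0$ with
$|F_0|\leq1$ that vanishes outside a set of measure $3|\Pi|$. Write
$$
\|F\|_*=|\Pi|^{-1/(k+1)}\|F\|_{k+1}.
$$
If we split $F_l$ into parts, then by H\"older's inequality a part $F$
contributes at most $C\|F\|_*|\Pi|$ to this integral.

Fix a smooth even $\psi\colon\R\to[0,1]$ that equals $1$ on $[-1,1]$ and
vanishes outside $[-2,2]$. Let $P_\lambda$ be the Fourier multiplier
$\psi(\xi/\lambda)$ in the $l$-th variable. It is bounded on every
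$L^p$, uniformly in $\lambda$. Put $\lambda_0=\delta^{-1/2}/\ell_l$.
Integration by parts gives
$\|P_{\lambda_0}F_l\|_\infty\leq C\lambda_0\delta\ell_l=C\delta^{1/2}$.
Since also $\|P_{\lambda_0}F_l\|_1\leq C|\Pi|$, we have
\begin{equation}\label{E:low}
\|P_{\lambda_0}F_l\|_*\leq C\delta^{1/4}.
\end{equation}

\subsection{Real polynomials}
Fix $B\geq1$ such that $|p_i(y)|\leq By^{d_i}$ for all $i$ and all
$y\geq1$.

\begin{lemma}\label{L:real}
Let $Y\geq2$ and let $y$ be uniform in $[Y/2,Y]$. The law of
$(p_1(y),\ldots,p_k(y))$ is smoothing on $\R^k$ at lengths
$\ell_i=BY^{d_i}$ down to $1/Y$, with constants independent of $Y$. If
the $p_i$ are monomials, it is smoothing down to $0$ for every $Y>0$.
\end{lemma}

\begin{proof}
By \eqref{E:low} we may replace $F_l$ by $F_l-P_{\lambda_0}F_l$, whose
Fourier transform in the $l$-th variable vanishes on
$[-\lambda_0,\lambda_0]$. The average over $[Y/2,Y]$ is twice the
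average over $[0,Y]$ minus the average over $[0,Y/2]$.
Theorem~\ref{T:weyl} applies to both, with $V=c\delta^{-1/2}$, and
proves the first claim.

Definition~\ref{D:smoothing} is invariant under dilating the coordinates
together with the lengths. For monomials, such dilations change $Y$
arbitrarily, so we can always arrange that $Y\geq\max(2,1/\delta)$.
\end{proof}

\subsection{Fractional powers}
We need a standard equidistribution estimate. It is the only place where
we use that the exponents are not integers.

\begin{lemma}\label{L:equi}
Let $\beta>0$ be a non-integer and let $A\geq1$. There are $C$ and
$0<\kappa\leq1/2$, depending on $\beta$ and $A$, such that the following
holds. Let $U\geq2$, $0<\lambda\leq U^A$, and let $I$ be an interval.
The proportion of integers $u\in(U,2U]$ with
$\lambda(u/U)^\beta\in I+\Z$ is at most
$C\bigl(|I|(1+1/\lambda)+U^{-\kappa}\bigr)$.
\end{lemma}

\begin{proof}
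If $\lambda\leq U^{1/2}$, the sequence meets $O(\lambda+1)$ translates of
$I$ (we may assume $|I|\leq1$), each in $O(|I|U/\lambda+1)$ terms. This
gives the claim.

Otherwise, by the Erd\H{o}s--Tur\'an inequality, it suffices to save a
fixed power of $U$ in $\sum_ue^{2\pi i\phi(u)}$ for
$\phi(u)=U^a(u/U)^\beta$ and $1/2\leq a\leq A+1$. Let
$r=\fl{a+3/2}\geq2$. As $\beta$ is not an integer, $|\phi^{(r)}|$ is
comparable to $\Delta=U^{a-r}\in[U^{-3/2},U^{-1/2}]$. Van der Corput's
derivative test \cite[Theorem 5.13]{Ti} bounds the sum by a constant
times
$$
U\Delta^{1/(2^r-2)}+U^{1-2^{2-r}}\Delta^{-1/(2^r-2)} .
$$
This is enough, because $\frac{3}{2(2^r-2)}<2^{2-r}$.
\end{proof}

Fix a positive integer $M$ such that every $Mc_i$ is an integer.

\begin{lemma}\label{L:fractional}
Let $U\geq H\geq2$ be integers. Let $n=uh^M$, where $u\in(U,2U]$ and
$h\in[1,H]$ are independent uniform integers. The law of
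$(\fl{n^{c_1}},\ldots,\fl{n^{c_k}})$ is smoothing on $\Z^k$ at lengths
$\ell_i=(2UH^M)^{c_i}$ down to $1/H$, with constants independent of $U$
and $H$.
\end{lemma}

\begin{proof}
Let $F_i$, $l$ and $\delta\geq1/H$ be as in
Definition~\ref{D:smoothing}. Extend the $F_i$ to $\R^k$ so that they
are constant on the cubes $x+[0,1)^k$, $x\in\Z^k$. The hypothesis on
$F_l$ continues to hold for real segments. We first prove the estimate
without integer parts:
\begin{equation}\label{E:nofloor}
\int_{\R^k}\Bigl|\E_{u,h}\prod_{i=1}^kF_i(z+u^{c_i}h^{Mc_i}e_i)\Bigr|\,dz
\leq C\delta^{\sigma_1}|\Pi|
\end{equation}
for some constant $\sigma_1>0$.

Since $\|F_l(\cdot+se_l)-F_l\|_1\leq2|s||\Pi|$, we have
$\|F_l-P_{1/\delta}F_l\|_1\leq C\delta|\Pi|$, and so
$\|F_l-P_{1/\delta}F_l\|_*\leq C\delta^{1/(k+1)}$. Together with
\eqref{E:low}, this allows us to replace $F_l$ by
$$
F=P_{1/\delta}F_l-P_{\lambda_0}F_l .
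$$
The frequencies $\xi$ of $F$ in the $l$-th variable satisfy
$\lambda_0\leq|\xi|\leq2/\delta$.

Take a $\kappa$ that serves in Lemma~\ref{L:equi} for all $\beta=c_i$,
with $A=(M+1)c_k+2$. Put $V=\delta^{-\kappa/(4k+4)}$ and
$\omega=VH^{-Mc_l}$, so that $\omega\leq V\delta$. Let
$$
\chi(\theta)=\sum_{\zeta}\psi\bigl((\theta-\zeta)/\omega\bigr),
$$
where $\zeta$ runs over all rationals with denominator at most $V$. For
small $\delta$ the summands have disjoint supports. Thus $\chi$ has
period $1$, takes values in $[0,1]$, and equals $1$ on the set
$\mathfrak M$ of Theorem~\ref{T:weyl}. Its Fourier coefficients have
$\ell^1$ norm at most $CV^2$. Let $Q_u$ be the multiplier
$\chi(u^{c_l}\xi)$ in the $l$-th variable. Then
$\|Q_uF\|_\infty\leq CV^2$.

We show that $Q_uF$ is small for most $u$. Let $\xi$ be a frequency of
$F$ and put $\lambda=|\xi|U^{c_l}$. For small $\delta$,
$$
2\omega<2^{-c_l}\delta^{-1/2}H^{-Mc_l}\leq\lambda\leq U^{c_l+2}.
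$$
If $\lambda\leq2^{-c_l-1}/V$, then $2\omega<|u^{c_l}\xi|\leq1/(2V)$, and
$\chi(u^{c_l}\xi)=0$ for every $u$. Otherwise we apply
Lemma~\ref{L:equi} to the at most $V^2$ intervals of length $4\omega$
that support $\chi$ modulo $1$. In both cases
$$
\E_u\,\chi(u^{c_l}\xi)^2\leq CV^2(\omega V+U^{-\kappa})
\leq CV^4\delta^\kappa .
$$
Plancherel's theorem and the uniform bound on $Q_uF$ now give
\begin{equation}\label{E:major}
\E_u\|Q_uF\|_*^{k+1}\leq CV^{2(k-1)}V^4\delta^\kappa=C\delta^{\kappa/2}.
\end{equation}

It remains to treat $F-Q_uF$. Fix $u$ and restrict all the functions to
a coset of the lattice $\prod_iu^{c_i}\Z$, which we identify with
$\Z^k$. The average over $h$ becomes that of Theorem~\ref{T:weyl}, with
$q_i(h)=h^{Mc_i}$ and $Y=H$. The Fourier transform of $F-Q_uF$ in the
$l$-th variable vanishes when $u^{c_l}\xi\in\mathfrak M$. By Poisson
summation, that of its restriction vanishes on $\mathfrak M$ for almost
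every coset. Apply Theorem~\ref{T:weyl} and integrate over the cosets
using H\"older's inequality. The contribution of $F-Q_uF$ is at most
$$
C(V^{-c}+H^{-c})(1+\|Q_uF\|_*)|\Pi| .
$$
Averaging over $u$ and using \eqref{E:major} proves \eqref{E:nofloor}.

To restore the integer parts, put $\rho=\delta^{\sigma_1/(k+1)}$. Call
$(u,h)$ bad if some $n^{c_i}$ has fractional part at least $1-\rho$. By
Lemma~\ref{L:equi} with $\lambda=U^{c_i}h^{Mc_i}\geq1$, this has
probability at most $C(\rho+\delta^\kappa)$. If $(u,h)$ is not bad,
$x\in\Z^k$ and $z\in x+[0,\rho)^k$, then
$F_i(z+n^{c_i}e_i)=F_i(x+\fl{n^{c_i}}e_i)$. Averaging over these $z$ and
summing over $x$, we bound the left side of \eqref{E:smoothing} by
$$
C\rho^{-k}\delta^{\sigma_1}|\Pi|+C(\rho+\delta^\kappa)|\Pi| .
$$
This is at most $C\delta^c|\Pi|$, as required.
\end{proof}

\section{Multiple recurrence}\label{S:recurrence}

\subsection{Regular levels}
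For $r\in\Z$ let $\cD_r$ be the partition of $\R$ into the intervals
$[a2^r,(a+1)2^r)$, $a\in\Z$, and let $D_r(x)$ be the one containing $x$.
Fix integers $r_-<r_+$ and a Borel probability measure $\mu$ on
$[0,2^{r_+})$. We discard the null set of points that lie in a dyadic
interval of measure zero. Write
$$
\mu_r(x)=2^{-r}\mu(D_r(x))\quad(x\in\R),\qquad S_r=\{x\colon\mu_r(x)>0\}.
$$
The \emph{entropy deficiency} of $\mu$ is
$$
L=r_+-r_-+\sum_{D\in\cD_{r_-}}\mu(D)\log_2\mu(D).
$$
Given $0<\tau<1$ and $r_-<r\leq r_+$, let $B_r$ be the set of $x$ such
that
\begin{equation}\label{E:frostman}
\mu(D_{r-m}(x))\leq2^{(3\tau-1)m}\mu(D_r(x))
\quad\text{for all }0\leq m\leq r-r_- .
\end{equation}

\begin{lemma}\label{L:levels}
We have $\sum_{r_-<r\leq r_+}(1-\mu(B_r))\leq2\tau^{-3}L$.
\end{lemma}

\begin{proof}
Call a dyadic interval $D$ unbalanced if one of its halves has measure
greater than $(1+\tau)\mu(D)/2$. The entropy of such a splitting is at
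most $1-\tau^2/2$ bits. Let $W(x)$ be the number of $r\in(r_-,r_+]$ for
which $D_r(x)$ is unbalanced. The chain rule for entropy gives
$\int W\,d\mu\leq2\tau^{-2}L$.

Suppose that \eqref{E:frostman} fails for some $m$. Since
$(1+\tau)^m2^{\tau m}\leq2^{3\tau m}$, more than $\tau m$ of the
intervals $D_{r'}(x)$ with $r-m<r'\leq r$ are unbalanced. For fixed $x$,
choose such a block $(r-m,r]$ for the largest $r$ with $x\notin B_r$,
then for the largest such $r$ not yet covered, and so on. The blocks are
disjoint, so their total length is at most $W(x)/\tau$. This bounds the
number of $r$ with $x\notin B_r$. Integrate over $x$.
\end{proof}

\subsection{A relative counting estimate}
We record two elementary inequalities. First, for any probability
measure, any function $0\leq\varphi\leq1$ and any positive functions
$\rho_1,\ldots,\rho_k$,
\begin{equation}\label{E:holder}
\int\varphi\,\rho_1\cdots\rho_k\geq
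\Bigl(\int\varphi\Bigr)^{k+1}\prod_{i=1}^k\Bigl(\int\rho_i^{-1}\Bigr)^{-1}.
\end{equation}
Indeed, apply H\"older's inequality to
$\varphi\leq(\varphi\prod_i\rho_i)^{1/(k+1)}\prod_i\rho_i^{-1/(k+1)}$, as
in Chu's lemma \cite[Lemma 1.6]{Chu}.

Second, let $w\colon\R\to[0,1]$ be constant on the intervals of
$\cD_{-m}$, and suppose that $2^{-m}\leq\eta\leq1$ and $|b|\leq\eta$.
Then
\begin{equation}\label{E:shift}
\sum_{I\in\cD_{-m},\ I\subset[0,1)}|I|\sup_{I+b}w\leq2\int_0^1w+8\eta .
\end{equation}
This holds because each interval of $\cD_{-m}$ meets at most two of the
sets $I+b$, and those that meet any lie in $[-2\eta,1+2\eta]$.

Given $K,\sigma$ and $0<\eta<1/4$, we set
\begin{equation}\label{E:parameters}
m_0=\Bigl\lceil\frac2\sigma\log_2\frac{4K}{\eta^2}\Bigr\rceil,\qquad
\tau=\min\Bigl(\frac{\sigma}{36k},\frac{\eta}{3m_0}\Bigr),
\end{equation}
and define $B_r$ with this $\tau$. The point of the next result is that
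$\tau$ does not depend on the depth $m_1$ or on how sparse $\mu$ is.

\begin{proposition}\label{P:relative}
Let $m_1\geq m_0$ be an integer, and let $\nu$ be smoothing on $\K^k$ at
lengths $\ell_1,\ldots,\ell_k$ down to $2^{-m_1}$, with constants
$K,\sigma$. Put $r_i=\lceil\log_2(\ell_i/\eta)\rceil$. Assume that
$$
r_1-r_-\geq2m_1,\qquad r_{i+1}-r_i\geq2m_1\ \ (i<k),\qquad r_k\leq r_+,
$$
and that $r_1\geq2m_1$ if $\K=\Z$. If $\mu(B_{r_i})\geq1-\eta$ for every
$i$, then
$$
\iint\prod_{i=1}^k\mu_{r_i-m_1}(x+a_i)\,d\nu(a)\,d\mu(x)
\geq(1-C_0\eta)\prod_{i=1}^k|S_{r_i}|^{-1},
$$
where $C_0$ depends only on $k$ and $\sigma$.
\end{proposition}

\begin{proof}
Identify each $D\in\cD_{r_i}$ of positive measure with $[0,1)$ by the
increasing affine map. Let $t_i(x)\in[0,1)$ be the position of $x$ in
$D_{r_i}(x)$, and write $b_i=2^{-r_i}a_i$, so that $|b_i|\leq\eta$.

For $0\leq m\leq m_1$ define $u^m_{i,D}\colon\R\to[0,\infty)$ as follows.
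It vanishes outside $[0,1)$. On the interval corresponding to
$I\in\cD_{r_i-m}$, $I\subset D$, its value is
$2^m\mu(I\cap B_{r_i})/\mu(D)$. By \eqref{E:frostman},
\begin{equation}\label{E:ubound}
0\leq u^m_{i,D}\leq2^{3\tau m}.
\end{equation}
Put $B=\bigcap_iB_{r_i}$ and
$$
\Phi_m(x)=\int\prod_{i=1}^ku^m_{i,D_{r_i}(x)}(t_i(x)+b_i)\,d\nu(a).
$$

\emph{Step 1: the main term.} We claim that
\begin{equation}\label{E:mainterm}
\int_B(1-\Phi_{m_0})_+\,d\mu\leq24k\eta .
\end{equation}
Write $w_{i,D}=(1-u^{m_0}_{i,D})_+$. Since
$1-\prod_iu_i\leq\sum_i(1-u_i)_+$ for nonnegative $u_i$, it suffices to
show, for fixed $i$ and $a$, that
\begin{equation}\label{E:oneindex}
\sum_{D\in\cD_{r_i}}\int_{D\cap B_{r_i}}w_{i,D}(t_i(x)+b_i)\,d\mu(x)
\leq24\eta .
\end{equation}
By \eqref{E:parameters} and \eqref{E:ubound}, we have
$u^{m_0}_{i,D}\leq1+\eta\leq2$. Hence \eqref{E:shift} bounds the term
indexed by $D$ by $2\mu(D)\bigl(2\int_0^1w_{i,D}+8\eta\bigr)$. Moreover,
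$$
\int_0^1w_{i,D}\leq\int_0^1(1+\eta-u^{m_0}_{i,D})
=1+\eta-\frac{\mu(D\cap B_{r_i})}{\mu(D)} .
$$
Thus $\sum_D\mu(D)\int_0^1w_{i,D}\leq2\eta$, and \eqref{E:oneindex}
follows.

\emph{Step 2: the increments.} We claim that for $m_0\leq m<m_1$,
\begin{equation}\label{E:increment}
\int_B|\Phi_{m+1}-\Phi_m|\,d\mu\leq k(4K/\eta+2k)\,2^{-\sigma m/2}.
\end{equation}
Put $\Gamma=2^{3\tau(m+1)}$. Changing one factor at a time, we write
$\Phi_{m+1}-\Phi_m$ as a sum of $k$ functions of the form
$$
\Psi(x)=\int\prod_{i=1}^kg_{i,D_{r_i}(x)}(t_i(x)+b_i)\,d\nu(a).
$$
Here each $g_{i,D}$ vanishes outside $[0,1)$, is constant on the
intervals of $\cD_{-m-1}$, and is bounded in absolute value by $\Gamma$.
For one index $l$ we have $g_{l,D}=u^{m+1}_{l,D}-u^m_{l,D}$, which has
integral zero over every interval of $\cD_{-m}$.

We first discretize the positions. Let $Q=2^{2m+2}$ and
$n_i(x)=\fl{Qt_i(x)}$. For $t\in[0,1)^k$, let $\beta(t)$ be the
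$\nu$-probability that some $t_i+b_i$ lies within $1/Q$ of
$2^{-m-1}\Z$. Then $\int\beta\leq k2^{-m}$. For intervals
$D_i\in\cD_{r_i}$ of positive measure and $n\in\{0,\ldots,Q-1\}^k$, let
$\Theta_0(D_1,n_1,\ldots,D_k,n_k)$ be the average of
$$
\Bigl|\int\prod_{i=1}^kg_{i,D_i}(t_i+b_i)\,d\nu(a)\Bigr|+2\Gamma^k\beta(t)
$$
over the cube $\{t\colon\fl{Qt_i}=n_i\text{ for all }i\}$. Moving $t$
within this cube changes the product only on the event defining
$\beta(t)$. Therefore
\begin{equation}\label{E:discretize}
|\Psi(x)|\leq\Theta_0\bigl(D_{r_1}(x),n_1(x),\ldots,D_{r_k}(x),n_k(x)\bigr).
\end{equation}

Next we replace the intervals by the worst possible ones. For
$i=1,\ldots,k$ define
$$
\Theta_i(D_{i+1},n_{i+1},\ldots,D_k,n_k)
=\max_{D_i}\ \E_{n_i}\ \Theta_{i-1}(D_i,n_i,\ldots,D_k,n_k).
$$
The maximum is over the finitely many intervals of $\cD_{r_i}$ of
positive measure, and $n_i$ is uniform in $\{0,\ldots,Q-1\}$. We regard
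$\Theta_i$ as a function of $x$, as in \eqref{E:discretize}. Let
$$
B_i'=\{x\colon\mu(D_{r_i-2m-2}(x))\leq\Gamma^2Q^{-1}\mu(D_{r_i}(x))\}.
$$
Since $2m+2\leq2m_1$, this set contains $B_{r_i}$.

For $j>i$ we have $r_j-2m-2\geq r_i$. Hence $D_{r_j}(x)$, $n_j(x)$ and
${\bf 1}_{B_j'}(x)$ are constant on each $D\in\cD_{r_i}$. Within
$D\cap B_i'$, each value of $n_i(x)$ is taken on a set of measure at most
$\Gamma^2Q^{-1}\mu(D)$. Summing over these values and then over $D$, we
get
$$
\int_{B_i'\cap\cdots\cap B_k'}\Theta_{i-1}\,d\mu
\leq\Gamma^2\int_{B_{i+1}'\cap\cdots\cap B_k'}\Theta_i\,d\mu ,
$$
where the empty intersection is $\R$. It follows that
\begin{equation}\label{E:game}
\int_B|\Psi|\,d\mu\leq\Gamma^{2k}\Theta_k .
\end{equation}

Choose maximizers in the order $i=k,k-1,\ldots,1$. This produces
intervals $D_i(n)$, \emph{depending only on $n_{i+1},\ldots,n_k$}, such
that
$$
\Theta_k=\E_n\,\Theta_0(D_1(n),n_1,\ldots,D_k(n),n_k).
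$$
For $t\in[0,1)^k$ let $n(t)=(\fl{Qt_1},\ldots,\fl{Qt_k})$ and
$F_i(t)=\Gamma^{-1}g_{i,D_i(n(t))}(t_i)$, and let $F_i$ vanish
elsewhere. Because $D_i(n(t))$ does not depend on $t_i$,
$$
\Gamma F_i(t+b_ie_i)=g_{i,D_i(n(t))}(t_i+b_i)\qquad(t\in[0,1)^k).
$$
Consequently
$$
\Theta_k\leq\Gamma^k\int\Bigl|\int\prod_{i=1}^kF_i(t+b_ie_i)\,d\nu(a)\Bigr|\,dt
+2k\Gamma^k2^{-m}.
$$
For the same reason, the integral of $F_l$ over any segment parallel to
$e_l$ has absolute value at most $2^{1-m}$.

Now dilate the $i$-th coordinate by $2^{r_i}<2\ell_i/\eta$. We are in the
setting of Definition~\ref{D:smoothing}, with
$\Pi=\prod_i[0,2^{r_i})$ and $\delta=2^{2-m}/\eta\geq2^{-m_1}$. (If
$\K=\Z$, the dilated functions are constant on unit cubes, since
$r_1\geq2m+2$, and we view them as functions on $\Z^k$.) Hence
$$
\Theta_k\leq\Gamma^k(4K/\eta+2k)2^{-\sigma m}.
$$
Since $\Gamma^{3k}\leq2^{18k\tau m}\leq2^{\sigma m/2}$, this and
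\eqref{E:game} prove \eqref{E:increment}.

\emph{Step 3: conclusion.} By the choice of $m_0$, the bounds
\eqref{E:increment} have sum $O_{k,\sigma}(\eta)$. Together with
\eqref{E:mainterm} and $\mu(B)\geq1-k\eta$, this shows that
$\varphi=\min(\Phi_{m_1},1)$ satisfies
$\int\varphi\,d\mu\geq1-O_{k,\sigma}(\eta)$. By the definition of
$u^{m_1}_{i,D}$,
$$
\int\prod_{i=1}^k\mu_{r_i-m_1}(x+a_i)\,d\nu(a)
\geq\varphi(x)\prod_{i=1}^k\mu_{r_i}(x).
$$
Finally $\int\mu_{r_i}^{-1}\,d\mu=|S_{r_i}|$, and \eqref{E:holder}
completes the proof.
\end{proof}

\subsection{Choosing the scale}

\begin{proposition}\label{P:scale}
Given $k,K,\sigma$ and $\gamma>0$, there is $C_1$ with the following
property. Let $0<\varepsilon<1$, $0<\alpha\leq1$ and
$\theta=(\varepsilon\alpha/2)^{C_1}$, and let $N\in\K$ be positive. Let
$J$ be a finite set of integers. For $j\in J$ let $\nu_j$ be smoothing
on $\K^k$ at lengths $\ell_{1,j},\ldots,\ell_{k,j}$ down to $\theta$,
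with constants $K,\sigma$. Assume that for all indices
$$
\ell_{i,j}\leq\theta\ell_{i+1,j},\qquad\ell_{k,j}\leq\theta N,\qquad
|\log_2(\ell_{i,j}/\ell_{i,j'})|\geq\gamma|j-j'|,
$$
and that $\ell_{1,j}\geq1/\theta$ if $\K=\Z$.
\begin{enumerate}
\item If $|J|\geq C_1\varepsilon^{-5}\log(2/\alpha)$ and
$\Lambda\subset\K\cap[0,N)$ has measure $\alpha N$, then for some
$j\in J$
$$
\int\Bigl|\Lambda\cap\bigcap_{i=1}^k(\Lambda-a_i)\Bigr|\,d\nu_j(a)
\geq(1-\varepsilon)\alpha^{k+1}N .
$$
\item If $\K=\Z$, $|J|\geq C_1\varepsilon^{-3}\log^2(2/\alpha)$, and
$\Lambda\subset\Z^k\cap[0,N)^k$ has $\alpha N^k$ elements, then for some
$j\in J$
$$
\int\Bigl|\Lambda\cap\bigcap_{i=1}^k(\Lambda-a_ie_i)\Bigr|\,d\nu_j(a)
\geq(1-\varepsilon)\alpha^{k+1}N^k .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Here constants depend only on $k,K,\sigma,\gamma$. Let
$\eta=c\varepsilon$ with $c$ small, and define $m_0,\tau$ by
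\eqref{E:parameters}. Choose $m_1\geq m_0$ with
$m_1\leq C\log(2/\varepsilon\alpha)$ so that $\delta=2^{2-m_1}/\eta$
satisfies
\begin{equation}\label{E:tail}
K\delta^\sigma\leq\eta\alpha^{k+1}.
\end{equation}
Put $r_{i,j}=\lceil\log_2(\ell_{i,j}/\eta)\rceil$,
$r_+=\lceil\log_2N\rceil$ and $r_-=\min_jr_{1,j}-2m_1$. If $C_1$ is
large, then $\theta\leq2^{-m_1}$ and $2^{r_{k,j}}\leq\eta N$, and the
conditions on the levels in Proposition~\ref{P:relative} hold for every
$j$. For fixed $i$, each integer equals $r_{i,j}$ for at most
$1+1/\gamma$ values of $j$. Write $f={\bf 1}_\Lambda$.

(1) If $\K=\Z$, identify $\Lambda$ with $\Lambda+[0,1)$. Let $\mu$ be
normalized Lebesgue measure on $\Lambda$. Its entropy deficiency is at
most $\log_2(2/\alpha)$. By Lemma~\ref{L:levels}, the number of levels
$r$ with $\mu(B_r)<1-\eta$ is at most
$$
2\tau^{-3}\eta^{-1}\log_2(2/\alpha)\leq C\varepsilon^{-5}\log(2/\alpha).
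$$
So there is $j\in J$ for which none of the $r_i=r_{i,j}$ is such a
level. Let $g_i=\alpha N\mu_{r_i-m_1}$, the conditional expectation of
$f$ on $\cD_{r_i-m_1}$. As $|S_{r_i}|\leq(1+\eta)N$,
Proposition~\ref{P:relative} gives
$$
\iint f(x)\prod_{i=1}^kg_i(x+a_i)\,d\nu_j(a)\,dx
\geq(1-C\eta)\alpha^{k+1}N .
$$
The integral of $f-g_i$ over any interval has absolute value at most
$2^{r_i-m_1+1}\leq\delta\ell_{i,j}$. By Lemma~\ref{L:line} and
\eqref{E:tail}, replacing the $g_i$ by $f$ one at a time costs at most
$C\eta\alpha^{k+1}N$. This proves (1).

(2) For $0\leq r\leq r_+$, let $f_{i,r}$ be the average of $f$ over
dyadic segments of length $2^r$ parallel to $e_i$, and put
$H_i(r)=\E_{x\in\Lambda}\log f_{i,r}(x)$. For $r'\leq r$, the difference
$H_i(r')-H_i(r)$ is the relative entropy of the probability vector
$f_{i,r'}/|\Lambda|$ with respect to $f_{i,r}/|\Lambda|$. In particular
$H_i$ is nonincreasing. Also $H_i(0)=0$, and
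$H_i(r_+)\geq\log(\alpha/2)$ by Jensen's inequality. Hence the number of
$r\in[m_1,r_+]$ with $H_i(r-m_1)-H_i(r)>\eta^2/2$ is at most
$$
2\eta^{-2}m_1\log(2/\alpha)\leq C\varepsilon^{-3}\log^2(2/\alpha).
$$
Choose $j\in J$ so that, for every $i$, the level $r_i=r_{i,j}$ is not of
this kind. Put $g_i=f_{i,r_i-m_1}$ and $\rho_i=f_{i,r_i}$. Pinsker's
inequality gives $\|g_i-\rho_i\|_1\leq\eta|\Lambda|$.

Fix $a$ in the support of $\nu_j$. Where $\rho_i(x)>0$, let $w_i(x)$ be
the maximum of $(1-g_i(x'+a_ie_i)/\rho_i(x))_+$ over $x'$ in the dyadic
segment of length $2^{r_i-m_1}$ through $x$ parallel to $e_i$. Let
$w_i=0$ elsewhere. Applying \eqref{E:shift} on each dyadic segment of
length $2^{r_i}$, we find that
$\sum\rho_iw_i\leq2\|g_i-\rho_i\|_1+8\eta|\Lambda|$. Therefore
$$
\sum fw_i=\sum g_iw_i\leq\eta|\Lambda|+\sum\rho_iw_i\leq11\eta|\Lambda| .
$$
On $\Lambda$ we have
$\prod_ig_i(x+a_ie_i)\geq\varphi(x)\prod_i\rho_i(x)$, where
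$\varphi=\prod_i(1-w_i)$ has average at least $1-11k\eta$. Since
$\E_{x\in\Lambda}\rho_i(x)^{-1}\leq(1+\eta)/\alpha$, inequality
\eqref{E:holder} gives
$$
\sum_{x\in\Lambda}\prod_{i=1}^kg_i(x+a_ie_i)\geq(1-C\eta)\alpha^{k+1}N^k .
$$
Integrate over $a$, and replace the $g_i$ by $f$ using \eqref{E:tail}
and \eqref{E:smoothing} with $\Pi=[0,2N)^k$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:finite} and \ref{T:multi}]
Translate $\Lambda$ so that its coordinates lie in $[0,N)$. Let $\gamma$
be the least of $c_1$ and the differences $c_{i+1}-c_i$. Take $K,\sigma$
from Lemma~\ref{L:fractional} and $\theta$ from
Proposition~\ref{P:scale}. Put $H=\lceil1/\theta\rceil$, and let $j_0$ be
the least integer with $2^{j_0}\geq\max(n_0,H,\theta^{-1/\gamma})$. For
$j\geq j_0$, let $\nu_j$ be the measure of Lemma~\ref{L:fractional} with
$U=2^j$.

For Theorem~\ref{T:finite}, let $J$ consist of the first
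$\lceil C_1\varepsilon^{-5}\log(2/\alpha)\rceil$ integers $j\geq j_0$.
All the integers $n=uh^M$ that occur lie in $[n_0,n_0R_0]$, where
$R_0=(2/\alpha)^{C_2\varepsilon^{-5}}$ for a constant $C_2$. If the
constant in $R$ is large enough, then $R\geq R_0$ and
$\ell_{k,j}\leq(n_0R_0)^{c_k}\leq\theta N$. The other hypotheses of
Proposition~\ref{P:scale} hold by the choice of $j_0$. Part (1) bounds an
average over $n$ from below, so some $n$ satisfies the same bound.
Theorem~\ref{T:multi} follows in the same way from part (2).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:real} and \ref{T:fractal}(1)]
For Theorem~\ref{T:real}, repeat the last argument with $\gamma=1$ and
the measures of Lemma~\ref{L:real}, taking $Y=2^j$ and starting from the
least $j$ with $2^j\geq2n_0/\theta$.

For Theorem~\ref{T:fractal}(1), list the monomials in order of decreasing
degree. Take $N=1$, $\varepsilon=1/2$ and $Y=2^{-j}$, starting from the
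least $j$ with $2^j\geq B/\theta$. Proposition~\ref{P:scale}(1) produces a
configuration with $t\geq2^{-j-1}$ for some $j\leq C\log(2/\alpha)$.
\end{proof}

\section{Polynomial configurations in sets of large dimension}
\label{S:fractal}

\begin{proof}[Proof of Theorem~\ref{T:fractal}(2)]
List the monomials so that $d_1>\cdots>d_k$. Let $K,\sigma$ be the
constants of Lemma~\ref{L:real}. Fix $\eta<1/4$ with $C_0\eta\leq1/2$,
and define $m_0,\tau$ by \eqref{E:parameters}. Let $\kappa>0$ be small in
terms of these constants, and suppose that $\Lambda$ has dimension greater
than $1-\kappa$. By Frostman's lemma, after translating $\Lambda$, there
is a probability measure $\mu$ with compact support in
$\Lambda\cap[0,1)$ such that
\begin{equation}\label{E:dimension}
\|\mu_r\|_\infty\leq C_\mu2^{-\kappa r}\qquad(r\leq0).
\end{equation}

Let $n$ be large, and put $r_+=0$, $r_-=-(d_1+1)n$ and $m_1=\fl{n/8}$. By
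\eqref{E:dimension}, the entropy deficiency is at most
$\kappa(d_1+1)n+\log_2C_\mu$. For $n/2<j\leq n$, consider the measure of
Lemma~\ref{L:real} with $Y=2^{-j}$. Its levels in
Proposition~\ref{P:relative} are
$r_i=\lceil\log_2(B/\eta)\rceil-d_ij$, and for large $n$ they satisfy the
separation conditions there. If $\kappa$ is small and $n$ is large, then
Lemma~\ref{L:levels} shows that fewer than $n/4$ values of $j$ have
$\mu(B_{r_i})<1-\eta$ for some $i$. Fix any other $j$, let $\nu$ be the
corresponding measure, and put
$$
I_m=\iint\prod_{i=1}^k\mu_{r_i-m}(x+a_i)\,d\nu(a)\,d\mu(x).
$$
Since $|S_{r_i}|\leq1$, Proposition~\ref{P:relative} gives
$I_{m_1}\geq1/2$.

We show that $I_m$ stays positive. Let $m\geq m_1$, $s=r_1-2m-2$ and
$W=\|\mu_s\|_\infty$. For fixed $a$, the products in $I_m$ and $I_{m+1}$
are bounded by $W^k$. As functions of $x\in[0,1)$, they are constant on
the intervals of $\cD_s$, apart from intervals of total length at most
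$k2^{-m}$. So replacing $d\mu(x)$ by $\mu_s(x)\,dx$ changes each of
$I_m$ and $I_{m+1}$ by at most $k2^{-m}W^{k+1}$.

After this replacement we compare the two integrals one factor at a time.
The function $\mu_{r_l-m-1}-\mu_{r_l-m}$ is bounded by $W$ and has
integral zero on each interval of $\cD_{r_l-m}$. Lemma~\ref{L:line}, with
$\delta=2^{2-m}/\eta$, therefore gives
$$
|I_{m+1}-I_m|\leq C2^{-\sigma m}W^{k+1}.
$$
Since $m\geq\fl{n/8}$, we have $|s|\leq Cm$. If $\kappa$ is small, then
\eqref{E:dimension} gives $W^{k+1}\leq C_\mu^{k+1}2^{\sigma m/2}$. For
large $n$ it follows that $\sum_{m\geq m_1}|I_{m+1}-I_m|\leq1/4$, and so
$I_m\geq1/4$ for all $m\geq m_1$.

Thus for every $m\geq m_1$ there are $x$ in the support of $\mu$ and
$t\in[2^{-j-1},2^{-j}]$ such that each $x+p_i(t)$ lies within $2^{-m}$ of
that support. By compactness, there are such $x$ and $t$ for which all
the points $x+p_i(t)$ lie in the support, and hence in $\Lambda$. For
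large $n$ the $k+1$ points are distinct, because $t$ is small and
positive.
\end{proof}

\end{document}
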